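\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem{prop}{Proposition}
\newtheorem*{definition}{Definition}

\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{packing colorings of bounded degree graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Loh and Sudakov conjectured that a multipartite graph with parts of size $K$ and maximum degree at most $(1-\eps)K$ splits into $K$ independent transversals, provided that every vertex has $o(K)$ neighbors in each part. We prove this conjecture. We also show that the list packing number and the correspondence packing number of a graph of maximum degree $\Delta$ are at most $\Delta+O(\log^5\Delta)$, which is tight up to the additive term.
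\end{abstract}

\maketitle

\section{Introduction}\label{sec1}
We consider finite simple graphs, and logarithms are natural. Write $[K]=\{1,\dots,K\}$. A \textbf{line} of a matrix is a row or a column. For a matrix $X$, let $\|X\|$ be its operator norm, let $|X|_\lambda$ be the sum of the absolute values on the line $\lambda$, and let $X(A,B)$ be the sum of the entries with row in $A$ and column in $B$. Inequalities and maxima of matrices are taken entrywise, and $\langle X,Y\rangle$ is the entrywise inner product. We write $\one$ for the all-ones vector and $J$ for the $K\times K$ matrix whose entries are all $1/K$.

Greedy coloring finds one coloring of a graph of maximum degree $\Delta$ from lists of size $\Delta+1$. In a packing problem we want disjoint colorings that together use up every list. A general setting for such problems is the following.

\begin{definition}[Strong Coloring]
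Let $H$ be a graph whose vertex set is partitioned into independent sets of size $K$, called \textbf{parts}. A \textbf{strong coloring} is a proper coloring of $H$ in which every part receives each color of $[K]$ exactly once. Equivalently, it is a partition of $H$ into $K$ independent transversals. The \textbf{local degree} of $H$ is the largest number of neighbors that a vertex has in one part.
\end{definition}

\begin{definition}[Packing Number]
A \textbf{$K$-fold cover} of a graph $G$ has one part $L(v)$ of size $K$ for each $v\in V(G)$, a matching between $L(u)$ and $L(v)$ for each $uv\in E(G)$, and no other edges. The \textbf{correspondence packing number} $\chi_c^\star(G)$ is the least $K$ such that every $K$-fold cover has a strong coloring. The \textbf{list packing number} $\chi_l^\star(G)$ is defined using only the covers that arise from list assignments by matching equal colors.
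\end{definition}

These two parameters were introduced by Cambie, Cames van Batenburg, Davies and Kang \cite{CCDK1}. Clearly $\chi(G)\le\chi_l^\star(G)\le\chi_c^\star(G)$. Coloring one part at a time by Hall's theorem gives the following bound.

\begin{prop}\label{prop1}
\cite{CCDK1} If $G$ is $d$-degenerate and $K\ge 2d$, then every $K$-fold cover of $G$ has a strong coloring.
\end{prop}

The factor $2$ is necessary in terms of degeneracy \cite{CCDK1}. In terms of the maximum degree, the same authors expect that it can be removed.

\begin{conjecture}\label{conj1}
\cite{CCDK2} Every graph $G$ of maximum degree $\Delta$ satisfies $\chi_l^\star(G)\le\Delta+1$ and $\chi_c^\star(G)\le 2\lceil(\Delta+1)/2\rceil$.
\end{conjecture}

The best general bound known to us is $2\Delta-2$ for $\Delta\ge4$ \cite{CCDK2}. For complete graphs, the second assertion is a case of Fischer's conjecture \cite{Fi} as modified by K\"uhn and Osthus \cite{KO}, and Yuster \cite{Yu} proved $\chi_c^\star(K_n)\le1.78n$ for large $n$.

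A cover has local degree at most $1$. Loh and Sudakov \cite{LS} found one independent transversal under the much weaker hypotheses below, and conjectured that a complete decomposition exists.

\begin{conjecture}\label{conj2}
\cite{LS} For fixed $\eps>0$, a graph with parts of size $K$, maximum degree at most $(1-\eps)K$ and local degree $o(K)$ has a strong coloring.
\end{conjecture}

The closest earlier result is due to Chakraborti and Tran \cite{CT}, who obtained $(1-\eps)K$ disjoint independent transversals. We prove Conjecture \ref{conj2} in full.

\begin{theorem}\label{thm1}
For every $\eps\in(0,1)$ there is $\gamma>0$ such that every graph with parts of size $K$, maximum degree at most $(1-\eps)K$ and local degree at most $\gamma K$ has a strong coloring.
\end{theorem}

This already gives Conjecture \ref{conj1} asymptotically. For covers we can make the error polylogarithmic.

\begin{theorem}\label{thm2}
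There is an absolute constant $C$ such that, if $G$ has maximum degree $\Delta\ge2$ and $K\ge\Delta+C\log^5\Delta$, then every $K$-fold cover of $G$ has a strong coloring. In particular,
\begin{equation*}
\chi_l^\star(G)\le\chi_c^\star(G)\le\Delta+O(\log^5\Delta).
\end{equation*}
\end{theorem}

Complete graphs show that $\Delta+1$ colors can be necessary. We do not reach the exact values in Conjecture \ref{conj1}.

Our plan resembles Yang's deletion scheme \cite{Ya} for weak degeneracy, a parameter of Bernshteyn and Lee \cite{BL}. There every vertex has a budget, which drops when a neighbor is deleted, and a richer vertex may spare a poorer one. In Yang's regular graphs, most vertices are deleted after only about half of their neighbors. The few that come last survive because many earlier neighbors each spend a tiny surplus on them. Packings present the same difficulty, since Hall's theorem handles any vertex with at most $K/2$ earlier neighbors. We give each part a weight matrix, and regard the reciprocal of its largest entry as its budget. We order the deletions so that the deleted part is essentially as rich as its remaining neighbors, and spend a small surplus at each deletion to keep those neighbors colorable. No result of \cite{Ya} is needed.

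Several ideas are borrowed. Weights that form martingales go back to Johansson (see \cite{MR}), and were used one step at a time for online edge coloring in \cite{BSVW}. Choosing outcomes by means of Shearer's polynomial \cite{Sh,SS} is an idea of Harvey, Srivastava and Vondr\'ak \cite{HSV}. The reduction by repeated halving follows \cite{LS}.

Throughout, $\ell=\log K$. In Sections \ref{sec2} and \ref{sec3}, $K$ is larger than a suitable absolute constant.

\section{uniform weight matrices}\label{sec2}
Call a $K\times K$ matrix $W$ \textbf{$\delta$-uniform} if all its line sums lie in $[1-\delta,1+\delta]$ and $\|W-J\|\le\delta$. Such a matrix satisfies
\begin{equation}\label{mix}
\bigl|W(A,B)-|A||B|/K\bigr|\le\delta\sqrt{|A||B|}.
\end{equation}
We first show how to keep many matrices uniform at the same time. We use the Freedman inequality for matrices.

\begin{prop}\label{freed}
\cite[Corollary 1.3]{Tr} Let $X_1,\dots,X_n$ be real $d\times d$ martingale differences with $\|X_i\|\le R$, and let $\E_i$ denote expectation conditioned on the history before $X_i$. If $\sum_i\E_iX_iX_i^T$ and $\sum_i\E_iX_i^TX_i$ always have norm at most $V$, then
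\begin{equation*}
\Pr\Bigl(\Bigl\|\sum_iX_i\Bigr\|\ge t\Bigr)\le2d\exp\Bigl(-\frac{t^2/2}{V+Rt/3}\Bigr).
\end{equation*}
\end{prop}

The number of parts is not bounded in terms of $K$, so we also need a sequential form of the local lemma. For a graph $\Gamma$, a nonnegative vector $p$ on $V(\Gamma)$ and a set $S\subseteq V(\Gamma)$, let
\begin{equation*}
\Phi_S(p)=\sum_{I\subseteq S\text{ independent}}(-1)^{|I|}\prod_{v\in I}p_v.
\end{equation*}
Call $p$ \textbf{safe} if $\Phi_S(p)>0$ for every $S$. Taking $|S|=1$ shows that all entries of a safe vector are less than $1$.

\begin{lemma}\label{safe}
Let $\Gamma$ have maximum degree at most $D\ge1$.
\begin{enumerate}
\item[(a)] Every vector with entries in $[0,1/(4D)]$ is safe.
\item[(b)] Let $p$ be safe, and let $p'$ be a nonnegative random vector with finitely many values. If $p'=p$ outside a fixed clique and $\E p'\le p$, then some value of $p'$ is safe.
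\end{enumerate}
\end{lemma}
\begin{proof}
For $v\in S$ we have
\begin{equation}\label{rec}
\Phi_S=\Phi_{S-v}-p_v\Phi_{S\setminus N[v]}.
\end{equation}
For (a), we show $\Phi_S\ge(1-\frac1{2D})\Phi_{S-v}>0$ by induction on $|S|$. The induction hypothesis gives $\Phi_{S\setminus N[v]}\le(1-\frac1{2D})^{-D}\Phi_{S-v}\le2\Phi_{S-v}$, and \eqref{rec} completes the step.

For (b), write $V=V(\Gamma)$ and let $Q$ be the clique. For any $x$ agreeing with $p$ outside $Q$,
\begin{equation*}
\Phi_V(x)=\Phi_{V\setminus Q}(p)-\sum_{v\in Q}x_v\Phi_{V\setminus N[v]}(p).
\end{equation*}
Hence $\E\Phi_V(p')\ge\Phi_V(p)>0$. Fix a value $p'$ with $\Phi_V(p')>0$. Then $\Phi_V$ is affine, and so positive, on the segment from $p$ to $p'$. If $p'$ is not safe, take the first point of the segment at which some $\Phi_S$ vanishes. All the polynomials are nonnegative there, so \eqref{rec} gives $\Phi_V\le\Phi_S=0$, a contradiction.
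\end{proof}

Now consider finitely many matrices, each initially equal to $J$, that are changed in a sequence of steps. It is fixed in advance which matrices each step changes. A step changes at most $K^2$ matrices, and a matrix is changed at most $K^2$ times. Each matrix has its own fixed nonnegative numbers $R_j$, $a_j(\lambda)$ and $\delta_j$ such that, for all $j\ge1$ and all lines $\lambda$,
\begin{equation}\label{param}
\delta_j\ge\frac1K,\qquad \delta_j\ge200\ell\max_{1\le i\le j}R_i,\qquad \delta_j^2\ge200\ell\sum_{i=1}^jR_ia_i(\lambda).
\end{equation}
A matrix that has been changed $j$ times is \textbf{good} if it is $\delta_j$-uniform. A random matrix $X$ with finitely many values is \textbf{legal} as its $j$th increment if, for all $\lambda$,
\begin{equation}\label{legal}
|X|_\lambda\le R_j,\qquad \E|X|_\lambda\le a_j(\lambda),
\end{equation}
and every entry of $\E X$ has absolute value at most $K^{-8}$.

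\begin{lemma}\label{main}
Suppose that, after any history in which all matrices have stayed good, the next step has a probability distribution on finitely many outcomes under which all its increments are legal. Then the outcomes can be chosen so that all matrices stay good until the end.
\end{lemma}
\begin{proof}
First consider one matrix, and let an adversary choose legal distributions for its increments $X_1,X_2,\dots$ adaptively. For a vector $z$, the Cauchy--Schwarz inequality gives
\begin{equation*}
\|X_i^Tz\|^2\le R_i\sum_{\text{rows }x}|X_i|_x\,z_x^2,
\end{equation*}
and the same holds with rows and columns exchanged. Thus $\|X_i\|\le R_i$. Moreover, the two conditional second moment sums up to time $j$ have norm at most $\max_\lambda\sum_{i\le j}R_ia_i(\lambda)$. The same bounds hold for each line sum, viewed as a $1\times1$ matrix.

Subtracting the conditional means at most doubles the bound on the increments and does not increase the second moment sums. The means contribute at most $K^{-5}\le\delta_j/2$ to the norm or to a line sum. By Proposition \ref{freed} with $t=\delta_j/2$ and \eqref{param}, the probability that the matrix ever fails to be good is at most
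\begin{equation}\label{fail}
K^2(2K+1)\cdot2Ke^{-18\ell}\le K^{-5}.
\end{equation}

For this matrix, define $\varphi_j(W)$ by backward induction. It is $1$ if $W$ is not $\delta_j$-uniform. Otherwise it is $0$ if no changes remain, and it is $\sup_X\E\varphi_{j+1}(W+X)$ if some remain, where $X$ ranges over the legal $(j+1)$st increments. An adversary can approach each supremum arbitrarily closely, so $\varphi_0(J)\le K^{-5}$ by \eqref{fail}.

Let $\Gamma$ join two matrices if some step changes both. Its maximum degree is at most $K^4$. Let $p$ be the vector of the current values $\varphi_j(W)$ of all the matrices. It is initially safe by Lemma \ref{safe}(a). While it is safe, its entries are less than $1$, so all matrices are good. The next step then changes $p$ only on a clique, and $\E p'\le p$ by the definition of $\varphi$. By Lemma \ref{safe}(b), some outcome keeps $p$ safe.
\end{proof}

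A coloring of one part is a permutation matrix. By Birkhoff's theorem, every doubly stochastic matrix is the mean of a random permutation matrix. The next lemma supplies doubly stochastic matrices. For Theorem \ref{thm2} it is essential that its loss is quadratic in $\delta$.

\begin{lemma}\label{flow}
Let $\delta\le1/100$, and let $Y,Z$ be nonnegative and $\delta$-uniform. Suppose that all row sums of $Y$ and all column sums of $Z$ equal $1$. Then there is a doubly stochastic matrix $P$ with
\begin{equation*}
P\le(1+30\delta^2)\max(Y,Z)\qquad\text{and}\qquad\|P-J\|\le4/5.
\end{equation*}
\end{lemma}
\begin{proof}
Put $P^-=(Y+Z)/8$ and $P^+=(1+30\delta^2)\max(Y,Z)$. By Hoffman's circulation theorem \cite[Chapter 11]{Sc}, a doubly stochastic $P$ with $P^-\le P\le P^+$ exists if
\begin{equation}\label{hoff}
P^+(A,B)-P^-(\bar A,\bar B)\ge|A|+|B|-K
\end{equation}
for all sets $A$ of rows and $B$ of columns, where bars denote complements. By symmetry assume $|A|\le|B|$. Write $a=|A|$ and $m=|\bar B|\le|\bar A|$. The line sums of $Y$ give
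\begin{equation*}
Y(A,B)\ge a-(1+\delta)m+Y(\bar A,\bar B).
\end{equation*}
The right side of \eqref{hoff} is $a-m$, so it is enough to prove
\begin{equation*}
\Theta+30\delta^2Y(A,B)\ge0,\qquad\text{where }\Theta=Y(\bar A,\bar B)-P^-(\bar A,\bar B)-\delta m.
\end{equation*}

Suppose $a\ge K/4$, and put $z=\sqrt{|\bar A||\bar B|}\ge m$. By \eqref{mix}, we have $Y(A,B)\ge0.06K$ and
\begin{equation*}
\Theta\ge\frac{3z^2}{4K}-\frac94\delta z\ge-\frac{27}{16}\delta^2K,
\end{equation*}
which suffices.

Suppose $a<K/4$. Then \eqref{mix} gives $Y(A,\bar B)\le m/4+\delta\sqrt{am}$. Also $Y(\bar A,\bar B)\ge(1-\delta)m-Y(A,\bar B)$ and $P^-(\bar A,\bar B)\le(1/4+\delta/8)m$. Therefore
\begin{equation*}
\Theta\ge m/4-\delta\sqrt{am}\ge-\delta^2a.
\end{equation*}
If $m\ge a/2$, the middle expression is nonnegative. Otherwise $Y(A,B)\ge a/3$. This proves \eqref{hoff}.

Finally, $P-J=(I-J)P(I-J)$. The summand $P^-$ contributes at most $\delta/4$ to the norm of this product. The matrix $P-P^-$ is nonnegative with line sums at most $3/4+\delta/8$, and this also bounds its norm. So $\|P-J\|\le4/5$.
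\end{proof}

\section{upper bound of the packing number}\label{sec3}
To apply Lemma \ref{flow} without further loss, we must keep some line sums exactly equal to $1$. The following lemma is our saving operation. In it, $y$ holds the weights of the colors at one vertex, and a neighbor of that vertex takes color $i$ with probability $p_i$.

\begin{lemma}\label{save}
Let $0<\theta\le1/100$, and let $p,y$ be probability vectors on $[K]$ with entries at most $\theta$. There are probability vectors $y^{(1)},\dots,y^{(K)}$ and numbers $g_{ij}\in[0,1]$ such that
\begin{gather}
y^{(i)}_i=0,\qquad\sum_ip_iy^{(i)}=y,\qquad y^{(i)}\le(1+\theta+7\theta^2)y,\label{s1}\\
|y^{(i)}_j-y_j|\le(2\theta+g_{ij})y_j\qquad\text{for }j\ne i,\label{s2}\\
\sum_jy_jg_{ij}\le2\theta,\qquad\sum_ip_ig_{ij}\le2\theta.\label{s3}
\end{gather}
\end{lemma}
\begin{proof}
Put $\rho=1+\theta+5\theta^2$, and define
\begin{equation*}
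u_i=\rho(1-y_i)-1,\qquad w_j=\rho(1-p_j)-1,\qquad h=\sum_ip_iu_i=\sum_jy_jw_j.
\end{equation*}
All these numbers lie in $[3\theta^2,1.05\theta]$. So $g_{ij}=u_iw_j/h$ lies in $[0,0.4]$. The two sums in \eqref{s3} equal $u_i$ and $w_j$, which proves \eqref{s3}.

We now adjust $g$ so that these sums have the same values when the diagonal is omitted. Let $c_i=1/(1-p_i-y_i)\le1.03$ and
\begin{equation*}
\kappa=\frac{\sum_ip_iy_ic_ig_{ii}}{1+\sum_ip_iy_ic_i},\qquad t_i=c_i(g_{ii}-\kappa),\qquad b_{ij}=g_{ij}+y_it_i+p_jt_j-\kappa.
\end{equation*}
Then $\sum_ip_iy_it_i=\kappa$ and $b_{ii}=t_i$. It follows that
\begin{equation}\label{bsum}
\sum_{j\ne i}y_jb_{ij}=u_i,\qquad\sum_{i\ne j}p_ib_{ij}=w_j.
\end{equation}
Since $\sum_ip_iu_i=h$, we have $0\le\kappa\le1.03\max_iy_iw_i\le1.1\theta^2$. Hence $-1.2\theta^2\le t_i\le0.42$ and
\begin{equation}\label{bg}
-2\theta^2\le b_{ij}-g_{ij}\le\theta.
\end{equation}
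Set $y^{(i)}_i=0$, and $y^{(i)}_j=(\rho-b_{ij})y_j$ for $j\ne i$. By \eqref{bsum}, each $y^{(i)}$ has sum $1$ and $\sum_ip_iy^{(i)}=y$. Nonnegativity, the upper bound in \eqref{s1}, and \eqref{s2} follow from \eqref{bg}.
\end{proof}

If we apply Lemma \ref{save} to every row, many rows might take weight from the same column at once. We prevent this by choosing the random permutation carefully. Put $\Lambda=5000\ell^3$.

\begin{lemma}\label{round}
Let $P$ be doubly stochastic with $\|P-J\|\le4/5$. Let $\mathcal M$ be a family of at most $2K^2$ matrices $M$ with entries in $[0,1]$ and $\langle M,P\rangle\le1$. Then there is a random permutation matrix $\pi$, supported on the positive entries of $P$, such that $\langle M,\pi\rangle\le\Lambda$ always holds for all $M\in\mathcal M$, and every entry of $\E\pi-P$ has absolute value at most $K^{-10}$.
\end{lemma}
\begin{proof}
Let $D=\lceil1200\ell^3\rceil$. For each row $x$, draw $D$ columns according to row $x$ of $P$, with all draws independent. Let $F$ be the matrix of relative frequencies, so its row sums are $1$, and let $c$ be the vector of its column sums. Consider the event that
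\begin{equation}\label{sample}
\|c-\one\|_\infty\le\frac1{4\ell},\qquad\|F-P\|\le\frac1{100},\qquad\langle M,F\rangle\le2\quad(M\in\mathcal M).
\end{equation}
By Chernoff bounds, the first and third conditions fail with probability at most $2Ke^{-25\ell}$ and $2K^2e^{-D/3}$. By Proposition \ref{freed} with $R=2/D$ and $V=1/D$, the second fails with probability at most $2Ke^{-\Omega(D)}$. The total is less than $K^{-20}$. From now on we condition on \eqref{sample}. Then $\E F$ is within $K^{-20}$ of $P$ in every entry.

We next construct a linear way to correct column sums. The matrix
\begin{equation*}
S=I-\tfrac12\diag(c)+\tfrac12F^TF
\end{equation*}
is symmetric, positive semidefinite and doubly stochastic. For a unit vector $z\perp\one$ we have $\|Fz\|\le0.81$, so $z^TSz\le1-0.99/2+0.81^2/2<e^{-1/6}$. Thus every $f\perp\one$ satisfies
\begin{equation*}
\|S^nf\|_\infty\le\min(1,\sqrt Ke^{-n/6})\|f\|_\infty.
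\end{equation*}
The vector $\beta=\frac12\sum_{n\ge0}S^nf$ therefore has $\|\beta\|_\infty\le2\ell\|f\|_\infty$, and it solves $(\diag(c)-F^TF)\beta=f$. Define a matrix $C_F(f)$ by
\begin{equation*}
C_F(f)_{xi}=F_{xi}\bigl(\beta_i-(F\beta)_x\bigr).
\end{equation*}
It is linear in $f$, its row sums are $0$, its column sums are given by $f$, and
\begin{equation}\label{corr}
|C_F(f)_{xi}|\le4\ell\|f\|_\infty F_{xi}.
\end{equation}

Let $(F',c')$ be an independent copy of $(F,c)$, and let each copy correct the error of the other:
\begin{equation*}
Q=\tfrac12\bigl(F-C_F(c'-\one)+F'-C_{F'}(c-\one)\bigr).
\end{equation*}
All line sums of $Q$ are $1$, and $Q\ge0$ by \eqref{sample} and \eqref{corr}. Independence and linearity give $\E C_F(c'-\one)=\E C_F(\E c'-\one)$, where $\|\E c'-\one\|_\infty\le K^{-19}$. So $\E Q$ is within $K^{-20}+4\ell K^{-19}\le K^{-10}$ of $P$ in every entry.

Given $F$ and $F'$, choose $\pi$ with mean $Q$ by Birkhoff's theorem. It is supported on the positive entries of $F+F'$, and these are at least $1/D$. Hence $\langle M,\pi\rangle\le D\langle M,F+F'\rangle\le4D\le\Lambda$.
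\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Proposition \ref{prop1} we may assume $K<2\Delta$. Put $s=2\cdot10^6\Lambda\ell=10^{10}\ell^4$. If $C$ is large enough, then $K$ is large and $K-\Delta\ge5s\ell$. By adding edges, we may also assume that the matchings of the cover are perfect.

Define the budgets by
\begin{equation*}
\sigma_0=K,\qquad\sigma_{j+1}=\sigma_j-1-4s/\sigma_j.
\end{equation*}
We have $\sigma_j\ge400s$ for all $j\le\Delta$. Indeed, if this holds before time $j$, then the earlier terms lie in $[2,K]$ and differ by at least $1$. So $\sum_{i<j}1/\sigma_i\le\ell$, and $\sigma_j\ge K-\Delta-4s\ell\ge400s$. Put
\begin{equation*}
\theta_j=\frac1{\sigma_j-s}\le\frac2{\sigma_j},\qquad\delta_j=\sqrt{\frac{s}{30\sigma_j}}\le\frac1{100}.
\end{equation*}
Since $\sigma_j(\theta_j+7\theta_j^2)\le1+4s/\sigma_j$, these numbers satisfy
\begin{equation}\label{caps}
\frac{1+30\delta_j^2}{\sigma_j}\le\theta_j,\qquad\frac{1+\theta_j+7\theta_j^2}{\sigma_j}\le\frac1{\sigma_{j+1}}.
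\end{equation}

We delete the vertices of $G$ one by one, always choosing a vertex with the fewest deleted neighbors. This order can be fixed in advance. When $u$ is deleted, we color $L(u)$. A pair $(x,c)\in L(v)\times[K]$ is \textbf{blocked} if a neighbor of $x$ has already received color $c$.

Each vertex $v$ has two matrices $Y_v,Z_v$ indexed by $L(v)\times[K]$, initially equal to $J$. While $v$ is present and has $j$ deleted neighbors, we maintain the following.
\begin{enumerate}
\item[(i)] Both matrices have entries in $[0,1/\sigma_j]$ and vanish on blocked pairs. The row sums of $Y_v$ and the column sums of $Z_v$ equal $1$.
\item[(ii)] Both matrices are $\delta_j$-uniform.
\end{enumerate}

Suppose that (i) and (ii) hold, and that the next vertex $u$ has $i$ deleted neighbors. Apply Lemma \ref{flow} to $Y_u,Z_u$. The resulting matrix $P$ vanishes on the blocked pairs of $u$, and its entries are at most $\theta_i$ by \eqref{caps}. We will color $L(u)$ by a permutation matrix $\pi$ supported on the positive entries of $P$, so the coloring stays proper.

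Let $v$ be a remaining neighbor of $u$, with $j$ deleted neighbors. By the choice of $u$ we have $i\le j$, so $\theta_i\le\theta_j$. Identify $L(u)$ with $L(v)$ through the matching. For each $x\in L(v)$, apply Lemma \ref{save} with $\theta=\theta_j$ to row $x$ of $P$ and row $x$ of $Y_v$, and denote the resulting numbers by $g^x_{ac}$. If $\pi$ gives $x$ the color $a$, replace row $x$ of $Y_v$ by $y^{(a)}$. Update $Z_v$ in the same way, using columns in place of rows. By \eI need to finish this sentence with the two references: by \eqref{s1} and \eqref{caps}, property (i) is preserved for every $\pi$.

It remains to choose the distribution of $\pi$ so that Lemma \ref{main} maintains (ii). For each column $c$ of $Y_v$, define
\begin{equation*}
M^c_{xa}=\frac{(Y_v)_{xc}\,g^x_{ac}}{4\theta_j}\in[0,1].
\end{equation*}
The column sums of $Y_v$ are at most $2$, so $\langle M^c,P\rangle\le1$ by \eqref{s3}. Collect these matrices, and the corresponding ones for the rows of $Z_v$, over all remaining neighbors $v$. There are at most $2K^2$ of them. Take $\pi$ from Lemma \ref{round}.

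Let $X$ be the increment of $Y_v$. The permutation $\pi$ meets each line in exactly one entry, and this entry of $Y_v$ is at most $\theta_j$. By \eqref{s2} and \eqref{s3}, every row $x$ and every column $c$ satisfy
\begin{equation*}
|X|_x\le5\theta_j,\qquad|X|_c\le5\theta_j+4\theta_j\langle M^c,\pi\rangle.
\end{equation*}
Here $\langle M^c,\pi\rangle\le\Lambda$ and $\E\langle M^c,\pi\rangle\le2$. By the middle identity in \eqref{s1}, every entry of $\E X$ has absolute value at most $K\cdot K^{-10}$. The transposed estimates hold for $Z_v$. So both increments are legal with
\begin{equation*}
R_{j+1}=5\Lambda\theta_j,\qquad a_{j+1}(\lambda)=13\theta_j.
\end{equation*}

Finally, we check \eqref{param}. Clearly $\delta_j\ge1/K$. As the budgets decrease by at least $1$ at each step, $\sum_{i<j}\theta_i^2\le4/\sigma_j$. Therefore
\begin{equation*}
\max_{1\le i\le j}R_i\le\frac{10\Lambda}{\sigma_j},\qquad\sum_{i=1}^jR_ia_i(\lambda)\le\frac{260\Lambda}{\sigma_j},\qquad\delta_j\ge\delta_j^2\ge200\ell\cdot\frac{260\Lambda}{\sigma_j}.
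\end{equation*}
By Lemma \ref{main}, the outcomes can be chosen so that the process colors every part.
\end{proof}

\section{strong coloring of locally sparse graphs}\label{sec4}
We first prove Theorem \ref{thm1} under a stronger bound on the local degree. Two vertices of one part may now have their neighbors in quite different parts, so the deletion order is chosen at random.

\begin{theorem}\label{thm3}
For every $\eps\in(0,1)$ and all sufficiently large $K$, every graph with parts of size $K$, maximum degree at most $(1-\eps)K$ and local degree at most $K^{3/4}$ has a strong coloring.
\end{theorem}
\begin{proof}
Put $m=K^{3/4}$, $\delta=K^{-1/10}$ and $T=\lceil40/\eps^2\rceil$. Let $d_U(x)$ be the number of neighbors of $x$ in the part $U$. Assign each part independently and uniformly to one of $T$ rounds. Since $\sum_Ud_U(x)^2\le mK$, Hoeffding's inequality shows that the statement
\begin{equation}\label{rounds}
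x\text{ has at most }(1-\eps/2)K/T\text{ neighbors in each round}
\end{equation}
fails with probability $\exp(-\Omega_\eps(K^{1/4}))$. This event is mutually independent of all but at most $K^3$ of the other such events. By the Lov\'asz local lemma, we can fix an assignment for which \eqref{rounds} holds for all $x$. We color and delete the parts round by round, in a fixed order within each round.

Each part $V$ has a nonnegative matrix $W_V$ indexed by $V\times[K]$, initially equal to $J$. We keep it $\delta$-uniform and, while $V$ is present, zero on blocked pairs.

Let $U$ be the next part. Dividing $W_U$ by its row sums, or by its column sums, gives two $3\delta$-uniform matrices that are at most $W_U/(1-\delta)$. For large $K$, Lemma \ref{flow} therefore gives a doubly stochastic matrix
\begin{equation}\label{PW}
P\le(1+\eps/10)W_U.
\end{equation}
Color $U$ by a random permutation matrix $\pi$ with mean $P$. For each remaining part $V$ with an edge to $U$, let $A$ be the $V\times U$ adjacency matrix. Only one vertex of $U$ receives each color, so $A\pi$ is the $0/1$ matrix of the pairs blocked by $U$. Its mean is $q=AP$. Replace each entry $(W_V)_{xc}$ by
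\begin{equation}\label{update}
(W_V)_{xc}\,\frac{1-(A\pi)_{xc}}{1-q_{xc}}.
\end{equation}

We check that this is well defined and that the weights stay small. Let $\sigma_t=K-(1-\eps/4)Kt/T$ for $0\le t\le T$. Then $\sigma_t\ge\eps K/4$ and $\sigma_{t-1}/\sigma_t\le1+\eps/10$. We claim that all weights are at most $1/\sigma_t$ throughout round $t$, and argue by induction on the steps. By \eqref{rounds} and \eqref{PW}, the numbers $q_{xc}$ used at a fixed entry in round $t$, up to and including the current step, have sum at most
\begin{equation*}
\frac{(1+\eps/10)(1-\eps/2)K}{T\sigma_t}\le\frac{(1-\eps/4)K}{T\sigma_{t-1}}=1-\frac{\sigma_t}{\sigma_{t-1}}\le\frac12.
\end{equation*}
So the product of the denominators in \eqref{update} is at least $\sigma_t/\sigma_{t-1}$. The entry was at most $1/\sigma_{t-1}$ when the round began, and the claim follows.

In particular, all weights are at most $w=4/(\eps K)$, and all entries of $P$ are at most $2w$. The increment $X$ of $W_V$ has mean zero and satisfies
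\begin{equation*}
|X_{xc}|\le2w(AP+A\pi)_{xc}.
\end{equation*}
All line sums of $AP$ and $A\pi$ are at most $m$. Let $e(U,V)$ be the number of edges between $U$ and $V$. Then \eqref{legal} holds with $R=4wm$ and
\begin{equation*}
a(x)=4w\,d_U(x)\ \text{ for a row }x,\qquad a(c)=8w^2e(U,V)\ \text{ for a column }c.
\end{equation*}
For a fixed line, the sum of these numbers over all $U$ is at most $128/\eps^2$. Thus $R$ and the sums in \eqref{param} are $O_\eps(K^{-1/4})$, while $\delta^2=K^{-1/5}$. So \eqref{param} holds with $\delta_j=\delta$ for large $K$. Each part has edges to at most $K^2$ other parts, and Lemma \ref{main} completes the proof.
\end{proof}

To weaken the hypothesis on the local degree, we split the graph. Call a graph with parts of size $n$ an \textbf{$(n,\alpha,\beta)$-graph} if its maximum degree is at most $\alpha n$ and its local degree is at most $\beta n$.

\begin{lemma}\label{half}
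Let $n$ be sufficiently large and $\alpha\le1$. Every part of an $(n,\alpha,\beta)$-graph can be split into sets of sizes $n_1=\lfloor n/2\rfloor$ and $n_2=\lceil n/2\rceil$ so that, for $i=1,2$, the $i$th sets together induce an $(n_i,\alpha+3n^{-1/3},\beta+3n^{-1/3})$-graph.
\end{lemma}
\begin{proof}
Split the parts independently and uniformly at random. For a set $N$ of at most $n$ vertices, the number of its vertices in the $i$th sets is a sum of independent hypergeometric variables, with mean $|N|n_i/n$. By Hoeffding's inequality for sampling without replacement, it differs from its mean by more than $n^{2/3}$ with probability at most $2\exp(-2n^{1/3})$.

Call a vertex bad if this happens for its neighborhood, or for the intersection of its neighborhood with some part. This has probability at most $4(n+1)\exp(-2n^{1/3})$. It depends on at most $n$ parts, and each part affects at most $n^2$ vertices. By the Lov\'asz local lemma, some splitting has no bad vertex. Since $n^{2/3}\le3n^{-1/3}n_i$, this splitting is as required.
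\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Choose an integer $K_0$ such that Lemma \ref{half}, and Theorem \ref{thm3} with $\eps/2$ in place of $\eps$, hold for all part sizes at least $K_0$. Take it large enough that also
\begin{equation*}
24K_0^{-1/3}\le\eps/2,\qquad25K_0^{-1/3}\le(3K_0)^{-1/4}.
\end{equation*}
Let $\gamma=1/K_0$. If $K<K_0$, the graph has no edges and there is nothing to prove.

Otherwise, apply Lemma \ref{half} repeatedly to every graph whose parts have size at least $3K_0$. We obtain induced subgraphs with part sizes in $[K_0,3K_0)$, and these sizes add up to $K$. Each splitting multiplies the part size by at most $2/3$. So along any sequence of splittings, $\alpha$ and $\beta$ increase in total by at most
\begin{equation*}
3K_0^{-1/3}\sum_{r\ge0}(2/3)^{r/3}\le24K_0^{-1/3}.
\end{equation*}
Hence a final subgraph with part size $n$ has maximum degree at most $(1-\eps/2)n$ and local degree at most $25K_0^{-1/3}n\le n^{3/4}$. By Theorem \ref{thm3}, it has a strong coloring with $n$ colors. Using disjoint sets of colors on these subgraphs gives a strong coloring of the original graph.
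\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} A. Bernshteyn and E. Lee, Weak degeneracy of graphs, \emph{J. Graph Theory} 103 (2023).

\bibitem{BSVW} J. Blikstad, O. Svensson, R. Vintan and D. Wajc, Online edge coloring is (nearly) as easy as offline, \emph{Proc. STOC} (2024).

\bibitem{CCDK1} S. Cambie, W. Cames van Batenburg, E. Davies and R. J. Kang, Packing list-colorings, \emph{Random Structures Algorithms} 64 (2024).

\bibitem{CCDK2} S. Cambie, W. Cames van Batenburg, E. Davies and R. J. Kang, List packing number of bounded degree graphs, \emph{Combin. Probab. Comput.} 33 (2024).

\bibitem{CT} D. Chakraborti and T. Tran, Approximate packing of independent transversals in locally sparse graphs, arXiv preprint (2024).

\bibitem{Fi} E. Fischer, Variants of the Hajnal--Szemer\'edi theorem, \emph{J. Graph Theory} 31 (1999).

\bibitem{HSV} N. J. A. Harvey, P. Srivastava and J. Vondr\'ak, Computing the independence polynomial: from the tree threshold down to the roots, arXiv:1608.02282.

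\bibitem{KO} D. K\"uhn and D. Osthus, Embedding large subgraphs into dense graphs, in \emph{Surveys in Combinatorics 2009}, Cambridge University Press, 2009.

\bibitem{LS} P.-S. Loh and B. Sudakov, Independent transversals in locally sparse graphs, \emph{J. Combin. Theory Ser. B} 97 (2007).

\bibitem{MR} M. Molloy and B. Reed, \emph{Graph Colouring and the Probabilistic Method}, Springer, 2002.

\bibitem{Sc} A. Schrijver, \emph{Combinatorial Optimization: Polyhedra and Efficiency}, Springer, 2003.

\bibitem{SS} A. D. Scott and A. D. Sokal, The repulsive lattice gas, the independent-set polynomial, and the Lov\'asz local lemma, \emph{J. Stat. Phys.} 118 (2005).

\bibitem{Sh} J. B. Shearer, On a problem of Spencer, \emph{Combinatorica} 5 (1985).

\bibitem{Tr} J. A. Tropp, Freedman's inequality for matrix martingales, \emph{Electron. Commun. Probab.} 16 (2011).

\bibitem{Ya} Y. Yang, Weak degeneracy of regular graphs, arXiv:2309.12670.

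\bibitem{Yu} R. Yuster, On factors of independent transversals in $k$-partite graphs, \emph{Electron. J. Combin.} 28 (2021).

\end{thebibliography}

\end{document}
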